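\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\FF}{\mathbb F}
\newcommand{\UC}{B^{\mathrm{UC}}_q}
\newcommand{\Pl}{\delta^{\mathrm{Pl}}}

\title{Constant-composition codes that approach the channel bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotic rate of constant-composition codes up to an error
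that is exponentially small in the slope of the upper bound. For every alphabet,
composition and distance, an explicit convex program gives the rate within
$O(\omega Q^{-1/5})$, where $\omega$ is the relative weight, $\ln Q$ is the
slope, and the implied constant is absolute. The same estimate holds for the gap
between the true rate and the optimal quantum channel bound.

In particular, for fixed $q$ and small weight the rate of constant-weight codes
is $h_q(\omega)-h_q(\delta/2)+O(\omega\delta^{1/10})$. To this accuracy, sparse
codes are as dense as perfect codes would be, whereas the Gilbert--Varshamov
bound loses a term of order $\omega$ when $\delta$ is proportional to $\omega$.
At finite length, the Johnson bound for binary codes of weight $w$ is attained
up to a factor $e^{o(w)}$, at every distance, whenever $w\to\infty$ and
$w=o(n)$. This is the Erd\H os--Hanani packing statement on the exponential
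scale, for all sublinear block sizes and all strengths. Binary codes have
asymptotically the Hamming redundancy for all
$\omega\le\delta^{3/4+\varepsilon}$. We show that the same conclusion with an
exponent below $1/2$ would give unrestricted binary codes of rate above the
Gilbert--Varshamov bound.
\end{abstract}

\section{Introduction}

Write $A_q(n,d;\bm w)$ for the maximum number of $q$-ary words of length $n$
that have a common composition $\bm w$ and pairwise Hamming distances at least
$d$. Its exponential growth rate at relative distance $\delta$ and composition
rate $r$ is denoted by $R_q(\delta;r)$. The unrestricted rate $R_q(\delta)$ and
the constant-weight rate $R_q(\delta,\omega)$ are special cases. We know of no
point strictly between distance zero and the Plotkin threshold at which any of
these functions has been determined.

The classical upper bounds are those of Johnson~\cite{Joh62}, Elias and
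Bassalygo~\cite{Bas65}, and McEliece, Rodemich, Rumsey and Welch~\cite{MRRW77}.
They were improved this year by OpenAI~\cite{OAI26}, Alrabiah and
Guruswami~\cite{AG26}, and Gay, Jeronimo and Liu~\cite{GJL26}, and
Salmon~\cite{Sal26} found the exact binary Delsarte exponent. Akhiiarov,
Boyvalenkov, Cherkashin and Raigorodskii compared the bounds available at a
prescribed composition in~\cite{ABCR26a}. In~\cite{ABCR26b} they carried the
channel method of~\cite{AG26} over to this setting. They obtained a strictly
decreasing sequence of bounds $B_q^{(j)}(\delta;r)$, whose limit
$\UC(\delta;r)$ lies below their earlier envelope. We ask how far these bounds
are from the true rate.

The general lower bound is that of Gilbert and Varshamov (GV). For unrestricted
binary codes, its published improvements do not change the
rate~\cite{JV04,Sag26}. Tsfasman, Vl\u{a}du\c{t} and Zink~\cite{TVZ82} exceeded
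it over large alphabets, where algebraic-geometric codes approach the Singleton
bound. Ericson and Zinoviev~\cite{EZ87} applied the Kautz--Singleton
map~\cite{KS64} to these codes and exceeded the GV bound for binary codes of
small weight. If $\delta/(2\omega)\in(0,1)$ is fixed and $\omega\to0$, the
binary rate has order $\omega\ln(1/\omega)$. The GV bound, the
Ericson--Zinoviev bound and the upper bounds share this leading term, but both
lower bounds fall short in the term of order $\omega$
(Section~\ref{sec:comparison}).

More is known at fixed weight. R\"odl~\cite{Rod85} proved the conjecture of
Erd\H os and Hanani~\cite{EH63} that the Johnson bound is asymptotically
attained when $w$ and $d$ are fixed and $n\to\infty$. Kuzjurin~\cite{Kuz00} gave
explicit constructions, and Liu and Shangguan~\cite{LS25} proved nonbinary
versions. These results do not reach weights and distances that are linear in
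$n$. The algebraic construction of Graham and Sloane~\cite{GS80}, refined
in~\cite{XL05}, applies to every weight. Their bound at distance $2s+2$ is,
however, smaller than the Johnson bound by a factor of about $s!$.

\paragraph{Contribution.} We show that the upper bounds are asymptotically
correct wherever they are steep. Throughout, logarithms are natural and
$\omega=1-r_0$ is the relative weight. Consider the program
\[
 \Phi(\delta;r)=\min\Bigl\{\delta\ln Q+\sum_{x\ne0}r_x\ln\frac1{p_x}
 +\frac{r_0}{Q^2}\sum_{x\ne0}p_x:\quad
 Q\ge1,\ \ 0<p_x\le1,\ \ \sum_{x\ne0}p_x\le Q\Bigr\}.
\]

\begin{enumerate}[leftmargin=2em]
\item \emph{The rate at fixed composition} (Theorem~\ref{thm:main}). There is an
absolute constant $C$ such that, for every $q\ge2$, every composition $r$ and
every $0<\delta<2\omega$,
\[
 H(r)-\Phi(\delta;r)-C\omega Q^{-1/5}
 \le R_q(\delta;r)\le\UC(\delta;r)\le H(r)-\Phi(\delta;r),
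\]
where $Q$ is taken from a minimizer. The right-hand inequality is a case of the
classical Elias--Bassalygo bound. The left-hand inequality is the new one.

\item \emph{Sparse and diffuse compositions}
(Corollaries~\ref{cor:sparse}--\ref{cor:diffuse}). The error is
$O(\omega^{11/10})$ for small $\omega$, uniformly in the alphabet, the
composition and the distance. For fixed $q$ this gives
\[
 R_q(\delta,\omega)=h_q(\omega)-h_q(\delta/2)+O(\omega\delta^{1/10}),
\]
which settles the term of order $\omega$. The error also tends to zero when
$\delta\le\omega$ and the weight is spread over many symbols. The rate is then
given by a water-filling formula.

\item \emph{The Johnson bound} (Theorem~\ref{thm:johnson}). For all
$1\le t<w$,
\[
 A_2\bigl(n,2(w-t+1),w\bigr)=e^{-o(w)}\binom nt\Big/\binom wt
 \qquad\text{as }w\to\infty,\ w/n\to0.
\]
As a consequence, Frankl's bound for families with one forbidden intersection is
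tight on the same scale (Corollary~\ref{cor:frankl}).

\item \emph{Unrestricted binary codes} (Section~\ref{sec:unrestricted}). For
$\omega=\delta^a$ with $3/4<a<1$, the redundancy $h(\omega)-R_2(\delta,\omega)$
equals $h(\delta/2)+o(\delta)$. Here the GV bound is wrong already in the
leading term. We also prove a reverse Bassalygo--Elias inequality. It shows that
the same asymptotic for one exponent $a<1/2$ would give unrestricted binary
codes above the GV rate.
\end{enumerate}

The error term vanishes only in a limit. We do not determine $R_q(\delta;r)$
exactly at any fixed point, and we do not improve the lower bound on
$R_2(\delta)$. At the uniform composition our theorem adds nothing
to~\cite{TVZ82}.

The construction starts, as in~\cite{EZ87}, from an algebraic-geometric code
whose symbols select the nonzero entries of a word, one block of positions at a
time. We change it in two ways. First, most field symbols select nothing, and we
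keep only the exponentially rare codewords that produce the prescribed
composition. This allows a larger field than the block size suggests. When the
field size is close to the optimal parameter of the upper bound, the gain from
the field and the cost of the rare event combine to give that bound. Second, for
nonbinary alphabets each block carries two field symbols. The first depends only
on the position of the nonzero entry, so both kinds of agreement between
codewords are counted by zeros of a single function. The averaging over
translates is that of Bassalygo~\cite{Bas65}. Restricting each position to a
random subalphabet is closely related to the permutation transport
of~\cite{ABCR26a}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and states the results that we use.
Section~\ref{sec:main} states the main theorem, its corollaries and the binary
finite-length theorem. Sections~\ref{sec:proof} and~\ref{sec:johnson} contain
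the proofs. Section~\ref{sec:comparison} compares the result with earlier
bounds, and Section~\ref{sec:unrestricted} concerns unrestricted binary codes.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Codes, compositions and rates}

Let $\A=\{0,\dots,q-1\}$ with $q\ge2$. A word in $\A^n$ has composition
$\bm w=(w_0,\dots,w_{q-1})$ if each symbol $x$ occurs $w_x$ times. Its weight is
$w=n-w_0$. We write $A_q(n,d)$, $A_q(n,d,w)$ and $A_q(n,d;\bm w)$ for the
largest size of an unrestricted, constant-weight and constant-composition code
of minimum distance at least $d$.

For a probability vector $r$ on $\A$, let $R_q(\delta;r)$ be the supremum of
\[
 \limsup\frac1n\ln A_q(n,\lceil\delta n\rceil;\bm w)
\]
over all sequences of lengths $n\to\infty$ and compositions with $\bm w/n\to r$.
The rates $R_q(\delta)$ and $R_q(\delta,\omega)$ are the upper limits of
$\frac1n\ln A_q(n,\lceil\delta n\rceil)$ and
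$\frac1n\ln A_q(n,\lceil\delta n\rceil,\lceil\omega n\rceil)$. All rates and
bounds here are $\ln q$ times those of~\cite{ABCR26b}. With this normalization,
our constants $C$ and the constants in $O(\cdot)$ are absolute.

Put $H(r)=-\sum_xr_x\ln r_x$, let $h$ be the binary entropy function, and put
$h_q(x)=h(x)+x\ln(q-1)$. We use the expansion
\begin{equation}\label{eq:h}
 0\le x\ln(e/x)-h(x)\le x^2\qquad(0\le x\le1).
\end{equation}
For $r_\omega=(1-\omega,\frac\omega{q-1},\dots,\frac\omega{q-1})$ one has
$H(r_\omega)=h_q(\omega)$ and $R_q(\delta,\omega)=R_q(\delta;r_\omega)$;
see~\cite[Proposition~2.2]{ABCR26b}.

We assume that $r$ has full support, and write
\[
 \omega=1-r_0,\qquad \mu=\max_{x\ne0}r_x.
\]
Any symbol may play the role of $0$. The rate vanishes beyond the Plotkin
threshold $\Pl(r)=1-\sum_xr_x^2$. Since $\Pl(r)<2\omega$, the range
$0<\delta<2\omega$ contains all nontrivial distances.

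\subsection{The channel bound}

The bound $\UC(\delta;r)$ of~\cite{ABCR26b} is the infimum of the Holevo
information, at input distribution $r$, over classical--quantum channels whose
pretty good measurement errs with probability less than $\delta$. The level
$B_q^{(j)}(\delta;r)$ allows only channels that output a classical flag together
with a state of rank at most $j$. We need only the channels that output the flag
and nothing else.

\begin{proposition}[{\cite[Theorem~3.2(b) and \S5]{ABCR26b}}]
\label{prop:flags}
Let $r=\sum_ia_iv_i$ be a finite convex combination of probability vectors $v_i$
on $\A$, and suppose that $\sum_ia_i\Pl(v_i)<\delta$. Then for every $j\ge1$,
\[
 R_q(\delta;r)\le\UC(\delta;r)\le B_q^{(j)}(\delta;r)
 \le H(r)-\sum_ia_iH(v_i).
\]
\end{proposition}

This is the flag form of the cited theorem with a constant pure output in each
component. Such a component has Holevo information zero and error $\Pl(v_i)$.

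\subsection{Algebraic-geometric codes}

For distinct primes $\ell\ge5$ and $p$, the modular curve $X_0(p)$ over
$\FF_{\ell^2}$ has genus at most $(p+1)/12$ and at least $(\ell-1)(p+1)/12$
rational points~\cite{Ogg74,Iha81,TVZ82}. This gives the following form of the
Tsfasman--Vl\u{a}du\c{t}--Zink theorem, valid at every length.

\begin{lemma}\label{lem:ag}
Let $F=\ell^2$ for a prime $\ell\ge5$, and let $1\le k\le N$ be integers. There
is a linear code $L\subseteq\FF_F^N$ of dimension at least $k-10N/\sqrt F$ in
which two distinct words agree in fewer than $k$ coordinates.
\end{lemma}

\begin{proof}
For $N\le F$ take a Reed--Solomon code. Otherwise put $y=12N/(\ell-1)$. By
Bertrand's postulate, $(y,4y]$ contains two primes, and hence a prime
$p\ne\ell$. The curve $X_0(p)$ has at least $N$ rational points and genus
$g\le(4y+1)/12\le10N/\ell$. Choose $N$ rational points and a divisor of degree
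$k-1$ whose support avoids them. Its Riemann--Roch space has dimension at least
$k-g$, and a nonzero function in it vanishes at no more than $k-1$ of the chosen
points. Evaluation at these points gives $L$.
\end{proof}

Baker, Harman and Pintz~\cite{BHP01} proved that $[y-y^{0.525},y]$ contains a
prime for all large $y$. Apply this with $y=\sqrt Q\,(1+\frac13Q^{-1/5})$. It
follows that for every sufficiently large real $Q$ there is a square $F$ of a
prime with
\begin{equation}\label{eq:prime}
 Q\le F\le Q\,(1+Q^{-1/5}).
\end{equation}

\section{The rate at fixed composition}
\label{sec:main}

\subsection{The redundancy program}

\begin{definition}\label{def:phi}
A pair $(Q,p)$ with $p=(p_x)_{x\ne0}$ is \emph{feasible} if
\[
 Q\ge1,\qquad 0<p_x\le1,\qquad m:=\sum_{x\ne0}p_x\le Q.
\]
For $\delta>0$, let $\Phi(\delta;r)$ be the minimum over feasible pairs of
\begin{equation}\label{eq:phi}
 \delta\ln Q+\sum_{x\ne0}r_x\ln\frac1{p_x}+\frac{r_0m}{Q^2}.
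\end{equation}
\end{definition}

The minimum is attained, because the terms of~\eqref{eq:phi} are nonnegative and
their sum tends to infinity when $Q\to\infty$ or some $p_x\to0$. In the
construction, $Q$ will be the approximate field size and $p_x$ the probability
that a position admits the symbol $x$.

\begin{theorem}[Two-sided estimate of the rate]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $q\ge2$, let
$r$ be a composition of full support, and let $0<\delta<2\omega$. If $(Q,p)$
minimizes~\eqref{eq:phi}, then for every $j\ge1$,
\begin{equation}\label{eq:main}
\begin{aligned}
 H(r)-\Phi(\delta;r)-C\omega Q^{-1/5}
 &\le R_q(\delta;r)\le\UC(\delta;r)\\
 &\le B_q^{(j)}(\delta;r)\le H(r)-\Phi(\delta;r).
\end{aligned}
\end{equation}
Moreover:
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item \emph{(Slope)} the function $\Phi(\cdot;r)$ is concave, and $\ln Q$ is the
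slope of a supporting line at $\delta$;
\item \emph{(Small distance)} $Q^2\ge2(1-\omega)/\delta$;
\item \emph{(Many symbols)} if $\delta\le\omega$, then $Q\ge\omega/\mu$.
\end{enumerate}
\end{theorem}

The proof is completed in Subsection~\ref{sec:proof-main}.

\subsection{Sparse and diffuse compositions}

\begin{corollary}[Sparse compositions]\label{cor:sparse}
For every $q$, every composition $r$ with $\omega\le1/2$, and every
$0<\delta<2\omega$,
\[
 R_q(\delta;r)=H(r)-\Phi(\delta;r)+O(\omega\delta^{1/10}),\qquad
 \UC(\delta;r)-R_q(\delta;r)=O(\omega\delta^{1/10}).
\]
\end{corollary}

\begin{corollary}[Constant-weight codes]\label{cor:cw}
Let $0<\delta<2\omega\le1$ and $\gamma=(1-\omega)/(q-1)$. Up to an error
$O(\omega\delta^{1/10})$, the redundancy $h_q(\omega)-R_q(\delta,\omega)$ equals
\[
 \Phi(\delta;r_\omega)=
 \begin{cases}
 \dfrac\delta2\ln\dfrac{2e(q-1)(1-\omega)}\delta,&\delta\le2\gamma,\\[9pt]
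 \delta\ln(q-1)+\gamma,&2\gamma\le\delta\le\omega+\gamma,\\[5pt]
 \omega\ln(q-1)+(\delta-\omega)\ln\dfrac{e(1-\omega)}{\delta-\omega},
 &\omega+\gamma\le\delta.
 \end{cases}
\]
In particular, if $(q-1)\delta\le1$, then
\begin{equation}\label{eq:hamming}
 R_q(\delta,\omega)=h_q(\omega)-h_q(\delta/2)+O(\omega\delta^{1/10}).
\end{equation}
\end{corollary}

A perfect code of distance $\delta n$ would contain a fraction
$e^{-nh_q(\delta/2)+o(n)}$ of all words. Formula~\eqref{eq:hamming} says that
this density is reached, up to the stated error, among the words of weight
$\omega n$.

\begin{corollary}[Diffuse compositions]\label{cor:diffuse}
Let $0<\delta\le\omega$. Choose $\theta\in(0,\mu]$ with
$\sum_{x\ne0}\min\{r_x,\theta\}=\delta$, and put
$\nu_x=\min\{r_x,\theta\}/\delta$ for $x\ne0$. Then
\[
 R_q(\delta;r)=H(r)-\delta H(\nu)+O\bigl((\mu/\omega)^{1/5}\bigr).
\]
\end{corollary}

\subsection{Binary codes of finite length}

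Let $1\le s<w$ and $t=w-s$. A binary code of weight $w$ and distance $2s+2$ is a
family of $w$-subsets of an $n$-set in which no $t$-set is covered twice.
Counting $t$-sets gives the Johnson bound~\cite{Joh62}
\begin{equation}\label{eq:J}
 A_2(n,2s+2,w)\le J(n,s,w):=\binom nt\Big/\binom wt
 =\binom nw\Big/\binom{n-w+s}s,
\end{equation}
with equality exactly when a Steiner system $S(t,w,n)$ exists.

\begin{theorem}[The Johnson bound is nearly attained]\label{thm:johnson}
There is an absolute constant $C$ such that, for all integers
$1\le s<w\le n/2$,
\[
 A_2(n,2s+2,w)\ge\frac{J(n,s,w)}{e\sqrt s}\,
 \exp\Bigl(-Cw\Bigl(\frac sn\Bigr)^{1/4}\sqrt{\ln\frac ns}\,\Bigr).
\]
In particular, $A_2(n,2s+2,w)=e^{-o(w)}J(n,s,w)$ uniformly in $s$ as
$w\to\infty$ and $w/n\to0$. For $0<\delta<2\omega<1$,
\begin{equation}\label{eq:binary}
 R_2(\delta,\omega)=h(\omega)-h(\delta/2)
 +O\bigl(\omega\delta^{1/4}\sqrt{\ln(2/\delta)}\,\bigr).
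\end{equation}
\end{theorem}

The proof, in Section~\ref{sec:johnson}, is the simplest instance of the
construction and can be read independently of Section~\ref{sec:proof}.

\section{Proof of the main theorem}
\label{sec:proof}

Throughout this section $0<\delta<2\omega$. For a feasible pair $(Q,p)$ we write
\[
 \zeta=\frac{r_0m}{Q^2},\qquad \pi_x=\frac{p_x}m\quad(x\ne0).
\]

\subsection{Optimality conditions}

\begin{lemma}\label{lem:kkt}
A feasible pair minimizes~\eqref{eq:phi} if and only if there is $\lambda\ge0$
such that
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item $\lambda+2\zeta\le\delta$, with equality if $Q>1$;
\item $\lambda=0$ or $m=Q$;
\item $(\lambda+\zeta)\pi_x\le r_x$ for every $x\ne0$, with equality if $p_x<1$.
\end{enumerate}
Every minimizer satisfies $\zeta\le\delta/2<\omega$ and $m\ge1$. If
$\delta\le\omega$, then $m\ge\omega/\mu$.
\end{lemma}

\begin{proof}
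In the variables $y=\ln Q$ and $z_x=\ln p_x$ we minimize the convex function
\[
 \delta y-\sum_{x\ne0}r_xz_x+r_0\sum_{x\ne0}e^{z_x-2y}
\]
under the convex constraints $y\ge0$, $z_x\le0$ and
$\ln\sum_{x\ne0}e^{z_x}\le y$. All of them can be satisfied strictly, so the
Karush--Kuhn--Tucker conditions are necessary and sufficient. Let $\lambda$ be
the multiplier of the last constraint. The stationarity equations say that the
multipliers of $y\ge0$ and $z_x\le0$ are $\delta-2\zeta-\lambda$ and
$r_x-(\lambda+\zeta)\pi_x$. Their nonnegativity and complementary slackness are
(i)--(iii).

Condition (i) gives $\zeta\le\delta/2$. Suppose first that $p_x<1$ for all $x$.
Summing (iii) gives $\lambda+\zeta=\omega$, so $\delta\ge\omega+\zeta>\omega$ by
(i). Since $\zeta<\omega$, we have $\lambda>0$, and hence $m=Q\ge1$.

Suppose now that some $p_x$ equals $1$. Then (iii) gives
$(\lambda+\zeta)/m\le\mu$. Each $p_x$ is either $1$ or $r_xm/(\lambda+\zeta)$,
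and is therefore at least $r_x/\mu$. Summing gives $m\ge\omega/\mu\ge1$.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
For every $j\ge1$ one has $B_q^{(j)}(\delta;r)\le H(r)-\Phi(\delta;r)$.
\end{proposition}

\begin{proof}
Take a minimizer and the number $\lambda$ from Lemma~\ref{lem:kkt}. We use the
flags
\[
 v_1=(0,\pi)\ \text{ of weight }\lambda,\qquad
 v_2=\frac{(r_0,\zeta\pi)}{r_0+\zeta}\ \text{ of weight }r_0+\zeta,
\]
and, for each $x\ne0$, the point mass at $x$ with weight
$r_x-(\lambda+\zeta)\pi_x$. The weights are nonnegative by (iii), and the
mixture is $r$. Point masses have zero entropy and zero Plotkin threshold. The
average error is therefore
\[
 \lambda\Pl(v_1)+(r_0+\zeta)\Pl(v_2)
 \le\lambda+(r_0+\zeta)-\frac{r_0^2}{r_0+\zeta}<\lambda+2\zeta\le\delta.
\]
The average entropy is
\[
 E=(\lambda+\zeta)H(\pi)+\zeta\ln\frac{r_0}\zeta
 +(r_0+\zeta)\ln\Bigl(1+\frac\zeta{r_0}\Bigr).
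\]
The last term is at least $\zeta$, since $(1+u)\ln(1+u)\ge u$. By (iii),
\[
 (\lambda+\zeta)H(\pi)=(\lambda+\zeta)\ln m+\sum_{x\ne0}r_x\ln\frac1{p_x}.
\]
By (ii), $\lambda\ln m=\lambda\ln Q$, and by definition $mr_0/\zeta=Q^2$. Hence
\[
 E\ge(\lambda+2\zeta)\ln Q+\sum_{x\ne0}r_x\ln\frac1{p_x}+\zeta=\Phi(\delta;r),
\]
where the equality follows from (i). Apply Proposition~\ref{prop:flags}.
\end{proof}

\subsection{From algebraic-geometric codes to a prescribed composition}

Two words $c,c'$ of the same weight $w$ satisfy
\begin{equation}\label{eq:overlap}
 2w-d_H(c,c')=\#\{i:c_i\ne0,\ c_i'\ne0\}+\#\{i:c_i=c_i'\ne0\}.
\end{equation}
The next construction turns each unit on the right into an agreement between two
words of a linear code.

\begin{proposition}[The construction]\label{prop:construction}
Let $F$ be the square of a prime $\ell\ge5$, and let $n=Nb$ with positive
integers $N,b$. Let $0<p_x\le1$ for $x\ne0$, and suppose that
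$m=\sum_{x\ne0}p_x$ satisfies
\[
 1\le m\le F,\qquad 4bm\le F^2.
\]
Then for every composition $\bm w$ of weight $w\le N$ and every integer
$1\le d\le2w$,
\begin{equation}\label{eq:construction}
 A_q(n,d;\bm w)\ge
 \binom Nwb^w\,\frac{w!}{\prod_{x\ne0}w_x!}\,
 \Bigl(\prod_{x\ne0}p_x^{w_x}\Bigr)
 \Bigl(1-\frac{bm}{F^2}\Bigr)^{N-w}F^{-d-20N/\sqrt F}.
\end{equation}
\end{proposition}

\begin{proof}
Divide the $n$ positions into $N$ blocks of size $b$.

\emph{Subalphabets.} For each position $i$ we choose a random set
$S_i\subseteq\A\setminus\{0\}$, independently of the other positions. Partition
$[0,m)$ into half-open intervals $I_x$ of lengths $p_x$, take $U_i$ uniform in
$[0,1)$, and let $S_i$ consist of those $x$ for which $I_x$ meets
$U_i+\mathbb Z$. Since $p_x\le1$,
\[
 \Pr[x\in S_i]=p_x,\qquad \mathbb E|S_i|=m,\qquad |S_i|\le\lceil m\rceil.
\]

\emph{Labels.} Each of the $F$ rows $\{\alpha\}\times\FF_F$ of $\FF_F^2$
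contains $\lfloor F/\lceil m\rceil\rfloor$ disjoint sets of size
$\lceil m\rceil$. Since $\lceil m\rceil\le\min\{F,2m\}$, this number is at least
$F/(4m)$. Thus there are at least $F^2/(4m)\ge b$ such sets in total. In each
block, assign a different one of them to each position $i$. Label the pairs
$(i,x)$ with $x\in S_i$ by distinct elements of the set assigned to $i$. Within
a block all labels are distinct, and the first coordinate of the label of
$(i,x)$ depends only on $i$.

Define $\psi:(\FF_F^2)^N\to\A^n$ block by block. If the element of $\FF_F^2$
attached to a block is the label of $(i,x)$, write $x$ in position $i$ and zeros
in the rest of the block. If it is not a label in that block, write zeros in the
whole block.

\emph{Distance.} Put $k=2w-d+1$, so that $1\le k\le2N$. Let
$L\subseteq\FF_F^{2N}$ be the code given by Lemma~\ref{lem:ag} at length $2N$.
Choose $a\in\FF_F^{2N}$ uniformly and independently of the sets $S_i$, and put
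\[
 Y=\{u\in a+L:\ \psi(u)\text{ has composition }\bm w\}.
\]
Let $u,u'\in Y$ be distinct, and put $c=\psi(u)$ and $c'=\psi(u')$. Suppose that
$c_i$ and $c_i'$ are both nonzero. Then $u$ and $u'$ agree in the first
coordinate of the block containing $i$. If also $c_i=c_i'$, they agree in both
coordinates of that block. Different such positions $i$ lie in different blocks.
By~\eqref{eq:overlap}, the vectors $u,u'$ agree in at least $2w-d_H(c,c')$
coordinates. By the choice of $L$ they agree in at most $2w-d$. Hence
$d_H(c,c')\ge d$. In particular $\psi$ is injective on $Y$, and
$A_q(n,d;\bm w)\ge|Y|$.

\emph{Size.} There are $\binom Nwb^ww!/\prod_{x\ne0}w_x!$ words of composition
$\bm w$ with at most one nonzero entry in each block. Fix such a word $c$. A
block in which $c_i=x\ne0$ has one preimage if $x\in S_i$ and none otherwise. A
zero block has $F^2-\sum_i|S_i|$ preimages, where $i$ runs over its positions.
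The blocks are independent, so
\[
 \mathbb E\,|\psi^{-1}(c)|=(F^2-bm)^{N-w}\prod_{x\ne0}p_x^{w_x}.
\]
Each vector of $\FF_F^{2N}$ lies in $a+L$ with probability
$F^{\dim L-2N}\ge F^{2w-d-20N/\sqrt F-2N}$. Summing over $c$ shows that
$\mathbb E|Y|$ is at least the right-hand side of~\eqref{eq:construction}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proof-main}

Part (a) holds because $\Phi(\cdot;r)$ is a minimum of affine functions of
$\delta$, and the one attached to $(Q,p)$ has slope $\ln Q$. By
Lemma~\ref{lem:kkt}, $Q^2=r_0m/\zeta\ge2r_0/\delta$, which is (b). The same
lemma and $Q\ge m$ give (c). The upper bounds in~\eqref{eq:main} are
Propositions~\ref{prop:flags} and~\ref{prop:upper}.

It remains to prove the lower bound. Fix an absolute constant $Q_0\ge8^4$ such
that~\eqref{eq:prime} can be satisfied for all $Q\ge Q_0$.

\emph{Bounded slope.} Suppose that $Q<Q_0$. Gibbs' inequality, applied to the
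probability vectors $(r_x/\omega)_{x\ne0}$ and $\pi$, gives
\[
 \sum_{x\ne0}r_x\ln\frac m{p_x}\ge\sum_{x\ne0}r_x\ln\frac\omega{r_x}
 =H(r)-h(\omega).
\]
Hence $H(r)-\Phi(\delta;r)\le h(\omega)+\omega\ln Q\le\omega\ln(eQ/\omega)$.
Part (b) and $\delta<2\omega$ give $1/\omega\le1+Q^2$. So
$H(r)-\Phi(\delta;r)=O(\omega)$, and for large enough $C$ the claim follows from
$R_q(\delta;r)\ge0$.

\emph{Choice of parameters.} Suppose that $Q\ge Q_0$. Choose $F$ as
in~\eqref{eq:prime}, and put
\[
 K=Q^{1/4},\qquad
 b=\max\Bigl\{1,\Bigl\lfloor\frac1{K\omega}\Bigr\rfloor\Bigr\},\qquad
 \beta=\frac{bm}{F^2}.
\]
Then $1/b\le2K\omega$. If $b=1$, then $\beta\le1/Q$. If $b\ge2$, then
$b\omega\le1/K$ and $r_0\ge1/2$, so
$\beta\le b\zeta/r_0\le2b\omega\le2/K$. In both cases
\[
 b\omega<1,\qquad \beta\le2/K\le1/4,\qquad 1\le m\le F.
\]
Apply Proposition~\ref{prop:construction} with $n=Nb$,
$d=\lceil\delta n\rceil$ and $w_x=\lfloor r_xn\rfloor$ for $x\ne0$. We have
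$w\le N$, and $d\le2w$ for large $N$ because $\delta<2\omega$. Letting
$N\to\infty$ gives
\begin{equation}\label{eq:four}
 R_q(\delta;r)\ge H(r)-\sum_{x\ne0}r_x\ln\frac1{p_x}-T_1-T_2-T_3-T_4,
\end{equation}
where
\begin{align*}
 T_1&=\delta\ln F,&
 T_2&=-\Bigl(\frac1b-\omega\Bigr)\ln(1-\beta),\\
 T_3&=h(\omega)-\frac{h(b\omega)}b-\omega\ln b,&
 T_4&=\frac{20\ln F}{b\sqrt F}.
\end{align*}

\emph{The four terms.} By~\eqref{eq:prime},
\[
 T_1\le\delta\ln Q+2\omega Q^{-1/5}.
\]
Since $1/b-\omega\le r_0/b$ and $-\ln(1-\beta)\le\beta(1+\beta)$,
\[
 T_2\le\frac{r_0m}{F^2}(1+\beta)\le\zeta+\frac{2\omega}K.
\]
The term $T_3$ is the cost of allowing only one nonzero entry in each block. It
vanishes for $b=1$. For $b\ge2$, formula~\eqref{eq:h} gives
\[
 T_3\le b\omega^2\le\frac\omega K.
\]
Finally, the cost of the genus is
\[
 T_4\le\frac{40K\omega\ln(2Q)}{\sqrt Q}=40\,\omega Q^{-1/4}\ln(2Q).
\]
Substituting these estimates into~\eqref{eq:four}, we obtain
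\[
 R_q(\delta;r)\ge H(r)-\Bigl(\delta\ln Q+\sum_{x\ne0}r_x\ln\frac1{p_x}
 +\zeta\Bigr)-O(\omega Q^{-1/5}).
\]
The expression in parentheses is $\Phi(\delta;r)$. \qed

\begin{remark}
The block size $b$ does not depend on $n$. Appending fewer than $b$ zeros gives
codes of the same asymptotic rate at all lengths, so the lower bound also holds
with $\liminf$ in place of $\limsup$.
\end{remark}

\subsection{Proofs of Corollaries~\ref{cor:sparse}--\ref{cor:diffuse}}

\begin{proof}[Proof of Corollary~\ref{cor:sparse}]
For $\omega\le1/2$, Theorem~\ref{thm:main}(b) gives $Q\ge\delta^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cw}]
If $\gamma\ge\omega$, only the first of the three ranges occurs. Take
$p_x=m/(q-1)$ and the following parameters.
\begin{center}
\begin{tabular}{lcccc}
\toprule
Range & $m$ & $Q$ & $\zeta$ & $\lambda$\\
\midrule
$\delta\le2\gamma$ & $q-1$ & $(q-1)\sqrt{2\gamma/\delta}$ & $\delta/2$ & $0$\\
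$2\gamma\le\delta\le\omega+\gamma$ & $q-1$ & $m$ & $\gamma$ & $\delta-2\gamma$\\
$\omega+\gamma\le\delta$ & $(1-\omega)/(\delta-\omega)$ & $m$ &
 $\delta-\omega$ & $2\omega-\delta$\\
\bottomrule
\end{tabular}
\end{center}
Each row is feasible and has $\lambda+2\zeta=\delta$ and
$\lambda+\zeta\le\omega$, with equality in the last row. So the conditions of
Lemma~\ref{lem:kkt} hold. Substitution in~\eqref{eq:phi} gives the stated values
of $\Phi$, and Corollary~\ref{cor:sparse} gives the error term. If
$(q-1)\delta\le1$, then $\delta\le2\gamma$, and~\eqref{eq:h} shows that
$\Phi(\delta;r_\omega)=h_q(\delta/2)+O(\delta\omega)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diffuse}]
For any feasible pair, $r_x\ge\delta\nu_x$ and Gibbs' inequality give
\[
 \sum_{x\ne0}r_x\ln\frac1{p_x}\ge\delta\sum_{x\ne0}\nu_x\ln\frac1{p_x}
 \ge\delta H(\nu)-\delta\ln m.
\]
Since $m\le Q$, it follows that $\Phi(\delta;r)\ge\delta H(\nu)$. Now take
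$p_x=\min\{1,r_x/\theta\}$ and $Q=m=\delta/\theta$. Here $p_x\ge r_x/\mu$, so
$m\ge\omega/\mu\ge1$. Both inequalities above become equalities, and therefore
$\Phi(\delta;r)\le\delta H(\nu)+\mu/\omega$. Apply Theorem~\ref{thm:main} with
part (c).
\end{proof}

\section{The Johnson bound}
\label{sec:johnson}

For binary words there is only one kind of agreement, so one field symbol per
block suffices. The field is then larger and the error smaller.

\begin{lemma}\label{lem:binary}
Let $F$ be the square of a prime $\ell\ge5$. If $1\le s<w\le N$, $1\le b<F$ and
$Nb\le n$, then
\[
 A_2(n,2s+2,w)\ge\binom Nwb^w\Bigl(1-\frac bF\Bigr)^{N-w}F^{-s-10N/\sqrt F}.
\]
\end{lemma}

\begin{proof}
Fix $B\subset\FF_F$ with $|B|=b$, and identify $Nb$ of the positions with
$\{1,\dots,N\}\times B$. To $u\in\FF_F^N$ attach the set
$\psi(u)=\{(i,u_i):u_i\in B\}$. Let $L$ be the code of Lemma~\ref{lem:ag} with
$k=w-s$. Distinct vectors in a coset of $L$ give sets with fewer than $w-s$
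common elements. Hence the vectors $u$ in one coset with $|\psi(u)|=w$ give
distinct words of a code of weight $w$ and distance at least $2s+2$. The whole
space contains $\binom Nwb^w(F-b)^{N-w}$ vectors with $|\psi(u)|=w$, and $L$ has
at most $F^{N-w+s+10N/\sqrt F}$ cosets. Take the coset containing the most such
vectors.
\end{proof}

Thus the binary code is obtained from a code of Ericson--Zinoviev type by
deleting most coordinates and keeping the words whose remaining weight is $w$.

\begin{proof}[Proof of Theorem~\ref{thm:johnson}]
Put $Q=n/s$ and $\eta=Q^{-1/4}\sqrt{\ln Q}$. Note that $Q>2$. If $Q$ is below an
absolute constant, then $\ln J(n,s,w)\le n=O(w)$ and $\eta$ is bounded away from
zero, so the claim holds for large $C$. We may therefore assume that $Q$ is
large. In particular $Q^{-2/5}\le\eta\le1/2$.

By~\eqref{eq:prime} choose $F=Q(1+\varepsilon)$ with
$0\le\varepsilon\le Q^{-1/5}$, and put
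\[
 b=\max\{1,\lfloor\eta n/w\rfloor\},\qquad N=\lfloor n/b\rfloor.
\]
Then $w\le N\le2w/\eta$ and $b/F\le\max\{1/Q,\eta s/w\}\le\eta$. We estimate the
factors in Lemma~\ref{lem:binary}.

If $b=1$, then $\binom Nwb^w=\binom nw$. If $b\ge2$, then $Nb>n-b$ and
$wb\le\eta n$, so
\[
 \binom Nwb^w\Big/\binom nw=\prod_{i=0}^{w-1}\frac{Nb-ib}{n-i}
 \ge(1-\eta)^w\ge e^{-2\eta w}.
\]
Next, $-\ln(1-u)\le u(1+u)$ for $0\le u\le1/2$, and $Nb/F\le s/(1+\varepsilon)$.
Therefore
\begin{align*}
 s\ln F-(N-w)\ln\Bigl(1-\frac bF\Bigr)
 &\le s\ln Q+s\Bigl(\ln(1+\varepsilon)+\frac1{1+\varepsilon}\Bigr)+s\eta\\
 &\le s\ln Q+s(1+\varepsilon^2)+s\eta\le s\ln(eQ)+2\eta w.
\end{align*}
Finally,
\[
 \frac{10N\ln F}{\sqrt F}\le\frac{20w}\eta\cdot\frac{2\ln Q}{\sqrt Q}=40\eta w.
\]
Together these give
\[
 A_2(n,2s+2,w)\ge\binom nw(eQ)^{-s}e^{-44\eta w}.
\]
On the other hand, $s!\le e\sqrt s\,(s/e)^s$ and $w\le n/2$, so
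\[
 \binom{n-w+s}s\ge\frac{(n-w)^s}{s!}
 \ge\frac{(eQ)^s}{e\sqrt s}\,e^{-2sw/n}
 \ge\frac{(eQ)^s}{e\sqrt s}\,e^{-2\eta w}.
\]
Comparison with~\eqref{eq:J} proves the finite-length bound.

Now let $n\to\infty$ with $w/n\to\omega$ and $s/n\to\delta/2$. The exponent of
$J(n,s,w)$ is $h(\omega)-y\,h(\delta/(2y))$, where $y=1-\omega+\delta/2$.
By~\eqref{eq:h} it equals $h(\omega)-h(\delta/2)+O(\delta\omega)$. This
proves~\eqref{eq:binary}.
\end{proof}

Let $f(n,k,t)$ be the largest size of a family of $k$-subsets of an $n$-set in
which no two members meet in exactly $t$ elements. Frankl~\cite{Fra83} proved
that if $t<k\le2t+1$ and $k-t$ is prime, then
\begin{equation}\label{eq:frankl}
 f(n,k,t)\le\binom nt\binom{2k-t-1}k\Big/\binom{2k-t-1}t,
\end{equation}
with equality when a Steiner system $S(t,2k-t-1,n)$ exists. His construction
works equally well with our packings.

\begin{corollary}[One forbidden intersection]\label{cor:frankl}
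Let $t<k\le2t+1$ with $k-t$ prime. If $k\to\infty$ and $k/n\to0$, then
$f(n,k,t)$ equals the right-hand side of~\eqref{eq:frankl} up to a factor
$e^{-o(k)}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:johnson} with $w=2k-t-1$ and $s=w-t$. It gives
$e^{-o(k)}\binom nt/\binom wt$ blocks of size $w$ with pairwise intersections
smaller than $t$. Take all $k$-subsets of these blocks. Two subsets of one block
meet in at least $2k-w=t+1$ elements. Subsets of different blocks meet in at
most $t-1$ elements, and in particular are distinct.
\end{proof}

\section{Comparison with earlier bounds}
\label{sec:comparison}

Take $q=2$, fix $\sigma=\delta/(2\omega)\in(0,1)$ and let $\omega\to0$.
By~\eqref{eq:binary} and~\eqref{eq:h},
\begin{equation}\label{eq:two-term}
 R_2(2\sigma\omega,\omega)=(1-\sigma)\,\omega\ln\frac1\omega
 +(1-\sigma+\sigma\ln\sigma)\,\omega
 +O\Bigl(\omega^{5/4}\sqrt{\ln\frac1\omega}\,\Bigr).
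\end{equation}

\paragraph{Gilbert--Varshamov.} The constant-weight GV bound is
\begin{equation}\label{eq:gv}
 h(\omega)-\omega h(\sigma)-(1-\omega)\,h\Bigl(\frac\delta{2(1-\omega)}\Bigr)
 =h(\omega)-h(\delta/2)-\omega h(\sigma)+O(\delta\omega).
\end{equation}
It is below the true rate by $(h(\sigma)+o(1))\,\omega$. For each fixed $q\ge3$
the loss is at least as large. Indeed, a ball of radius $2s$ in the
constant-weight space contains the $\binom ws\binom{n-w}s(q-1)^s$ words obtained
by replacing $s$ nonzero entries with $s$ nonzero entries at new positions, and
we compare with~\eqref{eq:hamming}.

\paragraph{Ericson--Zinoviev.} At $\omega=1/F$, with $F$ an even power of a
prime, the bound of~\cite{EZ87} is
\[
 \Bigl(1-\sigma-\frac1{\sqrt F-1}\Bigr)\,\omega\ln\frac1\omega.
\]
It misses the whole second term of~\eqref{eq:two-term}, which is positive for
$0<\sigma<1$.

\paragraph{Upper bounds.} For every alphabet, Corollary~\ref{cor:sparse} places
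the true rate and all the bounds $B_q^{(j)}$ and $\UC$ in one interval of length
$O(\omega^{11/10})$. No upper bound, obtained by any method, can improve on the
classical channel of Proposition~\ref{prop:upper} by more than this amount. Some
error term in~\eqref{eq:binary} is necessary. At the Plotkin threshold
$\delta=2\omega(1-\omega)$ the rate is zero, while $h(\omega)-h(\delta/2)$ is
asymptotic to $\omega^2\ln(1/\omega)$.

\section{Unrestricted binary codes}
\label{sec:unrestricted}

As $\delta\to0$, the redundancy $\ln2-R_2(\delta)$ lies between the Hamming
value $h(\delta/2)$ and the GV value $h(\delta)$. These differ by a factor
tending to two. The analogous question at weight $\omega=\delta^a$ is answered
by~\eqref{eq:binary} when $a>3/4$.

\begin{corollary}\label{cor:local}
Fix $3/4<a<1$. As $\delta\to0$, uniformly for $\delta/2<\omega\le\delta^a$,
\begin{equation}\label{eq:local}
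 h(\omega)-R_2(\delta,\omega)=h(\delta/2)+o(\delta).
\end{equation}
\end{corollary}

At $\omega=\delta^a$ the GV redundancy in~\eqref{eq:gv} is
$(2-a+o(1))\,h(\delta/2)$, so it is too large by the factor $2-a$.
Corollary~\ref{cor:local} also limits the Bassalygo--Elias inequality
$R_2(\delta)\le\ln2-h(\omega)+R_2(\delta,\omega)$. At these weights it cannot
improve the Hamming bound by more than $o(\delta)$, whichever constant-weight
bound is inserted.

We do not know the smallest exponent $a$ for which~\eqref{eq:local} holds. The
following inequality, proved by the usual deletion method, shows what a
substantial reduction would imply.

\begin{proposition}[Reverse Bassalygo--Elias inequality]\label{prop:reverse}
If $\omega+\delta<1/2$, then
\[
 R_2(\delta)\ge\ln2-h(\omega+\delta)+R_2(\delta,\omega).
\]
Consequently, if $h(\omega)-R_2(\delta,\omega)=(1+o(1))\,h(\delta/2)$ at
$\omega=\delta^a$ for some fixed $0<a<1/2$, then $R_2(\delta)>\ln2-h(\delta)$
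for all sufficiently small $\delta$.
\end{proposition}

\begin{proof}
Let $D$ be a binary code of length $n$, weight $w$ and distance $d$, and let $V$
be the size of a Hamming ball of radius $w+d$. Choose
$M=\lceil2^n/(2V)\rceil$ independent uniform centres $z_1,\dots,z_M$. For
$c\in D$, keep the word $z_i+c$ if its distance from every $z_k$ with $k\ne i$
exceeds $w+d$. This happens with probability at least $1-(M-1)V/2^n\ge1/2$. Kept
words with the same centre are at distance at least $d$. By the triangle
inequality, so are kept words with different centres. Hence
\[
 A_2(n,d)\ge\frac{2^n}{4V}\,A_2(n,d,w),
\]
which gives the first claim.

By concavity, $h(\omega+\delta)-h(\omega)\le\delta\ln(1/\omega)$. Under the
hypothesis of the second claim we therefore have
\[
 \ln2-R_2(\delta)\le\Bigl(a+\frac12+o(1)\Bigr)\,\delta\ln\frac1\delta,
\]
whereas $h(\delta)=(1+o(1))\,\delta\ln(1/\delta)$.
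\end{proof}

The exponent $3/4$ comes from two losses in Lemma~\ref{lem:binary}. Allowing at
most one nonzero entry in each block costs about $w^2/N$, and the genus costs
about $N\ln F/\sqrt F$. The range $a\le3/4$ remains open.

\begin{thebibliography}{99}

\bibitem{ABCR26a} A.~Akhiiarov, P.~Boyvalenkov, D.~Cherkashin and
A.~Raigorodskii, Envelopes of upper bounds for nonbinary constant-weight and
constant-composition codes, arXiv:2609.23869, 2026.

\bibitem{ABCR26b} A.~Akhiiarov, P.~Boyvalenkov, D.~Cherkashin and
A.~Raigorodskii, Quantum channel bounds for constant-composition codes,
arXiv:2611.10827, 2026.

\bibitem{AG26} O.~Alrabiah and V.~Guruswami, Binary code rate bounds via
classical--quantum channels, arXiv:2608.09347, 2026.

\bibitem{BHP01} R.~C. Baker, G.~Harman and J.~Pintz, The difference between
consecutive primes, II, \emph{Proc. London Math. Soc.} 83 (2001), 532--562.

\bibitem{Bas65} L.~A. Bassalygo, New upper bounds for error correcting codes,
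\emph{Problemy Peredachi Informatsii} 1:4 (1965), 41--44.

\bibitem{EH63} P.~Erd\H os and H.~Hanani, On a limit theorem in combinatorial
analysis, \emph{Publ. Math. Debrecen} 10 (1963), 10--13.

\bibitem{EZ87} T.~Ericson and V.~A. Zinoviev, An improvement of the Gilbert
bound for constant weight codes, \emph{IEEE Trans. Inform. Theory} 33 (1987),
721--723.

\bibitem{Fra83} P.~Frankl, An extremal set theoretical characterization of some
Steiner systems, \emph{Combinatorica} 3 (1983), 193--199.

\bibitem{GJL26} W.~Gay, F.~G. Jeronimo and L.~Liu, The Honeycomb framework for
code bounds, arXiv:2608.20287, 2026.

\bibitem{GS80} R.~L. Graham and N.~J.~A. Sloane, Lower bounds for constant
weight codes, \emph{IEEE Trans. Inform. Theory} 26 (1980), 37--43.

\bibitem{Iha81} Y.~Ihara, Some remarks on the number of rational points of
algebraic curves over finite fields, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA
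Math.} 28 (1981), 721--724.

\bibitem{JV04} T.~Jiang and A.~Vardy, Asymptotic improvement of the
Gilbert--Varshamov bound on the size of binary codes, \emph{IEEE Trans. Inform.
Theory} 50 (2004), 1655--1664.

\bibitem{Joh62} S.~M. Johnson, A new upper bound for error-correcting codes,
\emph{IRE Trans. Inform. Theory} 8 (1962), 203--207.

\bibitem{KS64} W.~H. Kautz and R.~C. Singleton, Nonrandom binary superimposed
codes, \emph{IEEE Trans. Inform. Theory} 10 (1964), 363--377.

\bibitem{Kuz00} N.~N. Kuzjurin, Explicit constructions of R\"odl's
asymptotically good packings and coverings, \emph{Combin. Probab. Comput.} 9
(2000), 265--276.

\bibitem{LS25} M.~Liu and C.~Shangguan, Approximate generalized Steiner systems
and near-optimal constant weight codes, \emph{J. Combin. Theory Ser. A} 209
(2025).

\bibitem{MRRW77} R.~J. McEliece, E.~R. Rodemich, H.~Rumsey and L.~R. Welch, New
upper bounds on the rate of a code via the Delsarte--MacWilliams inequalities,
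\emph{IEEE Trans. Inform. Theory} 23 (1977), 157--166.

\bibitem{Ogg74} A.~P. Ogg, Hyperelliptic modular curves, \emph{Bull. Soc. Math.
France} 102 (1974), 449--462.

\bibitem{OAI26} OpenAI, Improved bounds for binary and spherical codes, 2026.

\bibitem{Rod85} V.~R\"odl, On a packing and covering problem, \emph{European J.
Combin.} 6 (1985), 69--78.

\bibitem{Sag26} M.~Saglam, Linear codes exceeding the Gilbert--Varshamov bound,
arXiv:2612.08065, 2026.

\bibitem{Sal26} A.~Salmon, The rate of the Delsarte bound for binary codes and
spheres, arXiv:2610.21263, 2026.

\bibitem{TVZ82} M.~A. Tsfasman, S.~G. Vl\u{a}du\c{t} and Th.~Zink, Modular
curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound,
\emph{Math. Nachr.} 109 (1982), 21--28.

\bibitem{XL05} C.~Xing and J.~Ling, A construction of binary constant-weight
codes from algebraic curves over finite fields, \emph{IEEE Trans. Inform.
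Theory} 51 (2005), 3674--3678.

\end{thebibliography}

\end{document}
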